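\documentclass[11pt,leqno,oneside]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sharp Lower Bounds of Higher Closed and Neumann Eigenvalues of Compact Manifolds with Positive Ricci Curvature
\thanks{2020 Mathematics Subject Classification Primary 58J50, 35P15; Secondary 53C21, 53C24}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We bound the $k$-th closed or Neumann eigenvalue of a compact $n$-manifold
from below in terms of a positive lower bound of the Ricci curvature, for
$n+1\leq k\leq n(n+4)/4$. The bound is attained exactly by the round sphere,
the complex and quaternionic projective spaces and the Cayley plane. A closed
manifold that almost attains it is diffeomorphic to one of these spaces. This
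extends the theorems of Lichnerowicz, Obata and Petersen from the sphere to
all simply connected compact symmetric spaces of rank one.
\end{abstract}

\section{Introduction}\label{sec-intro}

Throughout, $M$ is a compact connected Riemannian manifold of dimension
$n\geq2$ whose boundary is empty or weakly convex, and
$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ are its closed or Neumann
eigenvalues, repeated according to multiplicity. If
\begin{equation}\label{ricci-bound}
\Ric(M)\geq (n-1)K>0,
\end{equation}
then, by Lichnerowicz \cite{lich} in the closed case and Escobar \cite{es} in
the Neumann case,
\begin{equation}\label{nK-bound}
\lambda_1\geq nK.
\end{equation}
Obata \cite{ob} showed that the round sphere is the only closed manifold with
equality. Petersen \cite{pe}, whose work was completed and sharpened by Aubry
\cite{au}, showed that a closed manifold with $\lambda_{n+1}$ close to $nK$ is
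diffeomorphic to the sphere.

A long series of papers refined (\ref{nK-bound}) by means of the diameter $d$.
After Li--Yau \cite{ly}, Zhong--Yang \cite{zy} and D.~Yang \cite{yang},
Ling \cite{ling} obtained
\[
\lambda_1\geq\frac{\pi^2}{d^2}+\frac{31}{100}(n-1)K
\]
as a step toward a conjecture of P.~Li, which has $1$ in place of $31/100$.
This problem is now closed. The optimal bound for $\lambda_1$ is the
eigenvalue of a one-dimensional model \cite{kr,cw,bq}, and the best
coefficient of $(n-1)K$ is $1/2$ \cite{sz,ac}.

Much less is known about what (\ref{ricci-bound}) forces on the rest of the
spectrum. The inequality $\lambda_k\geq nK$ is optimal for $k\leq n+1$. For
larger $k$, one would expect the round sphere to remain extremal, as it is for
the trace of the heat kernel \cite{bg}; see E.~Milman \cite{mi}.
Lin--Wang--Xu \cite{lwx} recently confirmed this for $n=2$. It fails in every
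dimension $n\geq3$, even for metrics on the sphere, by examples of Donnelly
\cite{do}, Aryan \cite{ar} and Lin--Wang--Xu. The question is then which
bounds and which extremal spaces take its place. We know of no published
optimal lower bound for $\lambda_k$ under (\ref{ricci-bound}) when $n\geq3$
and $k>n+1$.

In this paper we show that the projective spaces are extremal. The
multiplicity $k$ of the first eigenvalue of each compact symmetric space of
rank one, and the ratio of that eigenvalue to the Einstein constant, are as
follows (see \cite{be}).
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|ccccc}
 & S^n & \mathbf{OP}^2 & \mathbf{HP}^{n/4} & \mathbf{CP}^{n/2} & \mathbf{RP}^n\\
\hline
k & n+1 & 26 & \frac{n(n+6)}{8} & \frac{n(n+4)}{4} & \frac{n(n+3)}{2}\\
\lambda_1/\Ric & \frac{n}{n-1} & \frac43 & \frac{2(n+4)}{n+8} & 2 & \frac{2(n+1)}{n-1}
\end{array}
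\end{equation}
In every column, with $n=16$ for $\mathbf{OP}^2$, the ratio equals
\begin{equation}\label{Lambda-def}
\Lambda(n,k)=\frac{2n(k+1)}{(n-4)k+n(n+5)}.
\end{equation}
Our main result says that this number is a lower bound for all manifolds.

\begin{theorem}\label{main-thm}
Suppose that $M$ satisfies \textup{(\ref{ricci-bound})}, and let
$n+1\leq k\leq n(n+4)/4$. Then
\begin{equation}\label{main-bound}
\lambda_k\geq\frac{2n(k+1)}{(n-4)k+n(n+5)}\,(n-1)K.
\end{equation}
Equality holds if and only if $M$ is $S^n$, $\mathbf{CP}^{n/2}$,
$\mathbf{HP}^{n/4}$ or $\mathbf{OP}^2$, with the symmetric metric that has
$\Ric=(n-1)K$, and $k$ is the number assigned to that space in
\textup{(\ref{table})}.
\end{theorem}

The first case, $k=n+1$, is the Lichnerowicz--Obata theorem for
$\lambda_{n+1}$. The other end of the range takes the following form.

\begin{corollary}\label{cor-cp}
Under \textup{(\ref{ricci-bound})}, at most $n(n+4)/4$ eigenvalues lie in the
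interval $(0,2(n-1)K]$. This number is reached only by $\mathbf{CP}^{n/2}$
with the Fubini--Study metric that has $\Ric=(n-1)K$.
\end{corollary}

For example, $\Ric\geq3$ in dimension four implies $\lambda_8\geq6$, with
equality only for $\mathbf{CP}^2$. Likewise $\Ric\geq15$ in dimension sixteen
implies $\lambda_{26}\geq20$, with equality only for the Cayley plane. These
characterizations are stable.

\begin{theorem}\label{pinch-thm}
For every $n\geq2$ and $\eta>0$ there is $\epsilon=\epsilon(n,\eta)>0$ with the
following property. Let $M$ be closed with $\Ric\geq n-1$, and suppose that
\[
\lambda_k\leq(n-1)\Lambda(n,k)+\epsilon
\]
for some $k$ with $n+1\leq k\leq n(n+4)/4$. Then $(n,k)$ belongs to one of the
first four columns of \textup{(\ref{table})}. Moreover $M$ is diffeomorphic to
the space in that column, and lies within Gromov--Hausdorff distance $\eta$ of
its symmetric metric with $\Ric=n-1$.
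\end{theorem}

Among K\"ahler manifolds with a positive Ricci lower bound, the complex
projective space was characterized by its low eigenvalues by Chu--Wang--Zhang
\cite{cwz}, and H.~Wang \cite{wa} proved the corresponding almost rigidity.
The K\"ahler hypothesis lets those authors work with a smaller index. In
Theorems \ref{main-thm} and \ref{pinch-thm} there is no hypothesis on the
holonomy, the topology, the volume or the sectional curvature. The complex,
quaternionic or octonionic structure is part of the conclusion.

When the first $k$ nonzero eigenvalues coincide, neither an upper bound on $k$
nor a sign of the curvature is needed, and $\mathbf{RP}^n$ appears as well.

\begin{theorem}\label{mult-thm}
Suppose that $\Ric(M)\geq(n-1)K$ for some real $K$, and that $\lambda_1$ has
multiplicity $k\geq n+1$. Then
\[
(n-1)K\leq\frac{(n-4)k+n(n+5)}{2n(k+1)}\,\lambda_1 .
\]
Equality holds if and only if $M$ is a compact symmetric space of rank one
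with $\Ric=(n-1)K$.
\end{theorem}

In Theorem \ref{main-thm} some upper bound on $k$ is necessary. For $n\geq3$,
the round sphere violates (\ref{main-bound}) at $k=n+1+n(n+3)/2$. We do not
know whether (\ref{main-bound}) persists up to $k=n(n+3)/2$. At the indices
that do not occur in (\ref{table}), Theorem \ref{pinch-thm} shows that
(\ref{main-bound}) is not the best constant for closed manifolds. It is,
however, asymptotically optimal when $n$ and $k/n$ are large, because the
sphere has $\lambda_k=2(n+1)K$ for $n+2\leq k\leq n(n+4)/4$, while the right
side of (\ref{main-bound}) is at least
$\frac{n-1}{n+1}\cdot\frac{k+1}{k+n+5}$ times this value.

The proof applies the Bochner formula to all low eigenfunctions at once, as an
inequality between matrices. We pair it with a positive matrix that is
quadratic in the eigenfunctions and their gradients, and expand the result in
the spectrum. A family of cubic test polynomials then turns it into a bound on
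the number of eigenfunctions. Sum rules of this kind, obtained by expanding
products of eigenfunctions, were used for Einstein manifolds by
Bonifacio--Hinterbichler \cite{bh}. The quadratic map $x\mapsto xx^T$ was used
by Ros \cite{ro} to get eigenvalue inequalities for minimal submanifolds of
spheres, and the choice of a test polynomial with a double root follows the
linear programming method of Delsarte--Goethals--Seidel \cite{dgs}. In our
setting the manifold is not Einstein, no isometric immersion is given, and the
low eigenvalues may all be different. The last point is the main difficulty,
since some terms of the expansion are then negative. We remove them by giving
the $a$-th eigenfunction the weight $\lambda_a^{-3}$ and summing over the
permutations of each triple of eigenfunctions.

Section \ref{sec-pre-es} contains the Bochner inequality and its spectral
form. Theorems \ref{main-thm} and \ref{mult-thm} are proved in Section
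\ref{sec-proofs}, and Theorem \ref{pinch-thm} in Section \ref{sec-pinch}. The
elementary properties of the test polynomials are collected in Section
\ref{sec-functions}, which does not depend on the other sections.

\section{Preliminary Estimates}\label{sec-pre-es}

We normalize the volume measure of $M$ to have mass one, and use the same
normalizing factor on $\partial M$. Let $u_0=1,u_1,u_2,\dots$ be a complete
orthonormal system of real closed or Neumann eigenfunctions,
$\Delta u_j=-\lambda_ju_j$. Fix $N\geq1$. The indices $a,b,c$ run from $1$ to
$N$, and the index $j$ runs over all nonnegative integers. Define two
$N\times N$ matrices of functions by
\[
F_{ab}=u_au_b,\qquad G_{ab}=\langle\nabla u_a,\nabla u_b\rangle .
\]
Both are positive semidefinite, and $G$ has rank at most $n$ at every point.
By the product rule,
\begin{equation}\label{leibniz}
\tfrac12(\Delta+\lambda_a+\lambda_b)F_{ab}=G_{ab}.
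\end{equation}

\begin{lemma}\label{bochner-lemma}
Suppose that $\Ric\geq\rho$ for a real number $\rho$. Let $S=(S_{ab})$ be a
smooth function on $M$ with values in the positive semidefinite symmetric
matrices. Then
\begin{equation}\label{bochner}
\sum_{a,b}\int_M\Big\{-\frac12\langle\nabla S_{ab},\nabla G_{ab}\rangle
+\Big(\frac{\lambda_a+\lambda_b}{2}-\rho\Big)S_{ab}G_{ab}
-\frac{\lambda_a\lambda_b}{n}S_{ab}F_{ab}\Big\}\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $H_a=\nabla^2u_a+\frac{\lambda_a}{n}u_ag$ be the trace-free Hessian of
$u_a$. The matrix
\[
W_{ab}=\langle H_a,H_b\rangle+(\Ric-\rho g)(\nabla u_a,\nabla u_b)
\]
is positive semidefinite. The polarized Bochner formula reads
\begin{equation}\label{bochner-pt}
\tfrac12(\Delta+\lambda_a+\lambda_b)G_{ab}-\rho G_{ab}
-\frac{\lambda_a\lambda_b}{n}F_{ab}=W_{ab}.
\end{equation}
Suppose that $\partial M$ is not empty. Let $\nu$ be its outward unit normal
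and $h(X,Y)=\langle\nabla_X\nu,Y\rangle\ $ its second fundamental form, which
is nonnegative. By the Neumann condition, $\nabla u_a$ is tangent to
$\partial M$ and $\nabla^2u_a(X,\nu)=-h(X,\nabla u_a)$ for tangent $X$. Hence
\[
\partial_\nu G_{ab}=-2h(\nabla u_a,\nabla u_b).
\]
Multiply (\ref{bochner-pt}) by $S_{ab}$, sum, and integrate by parts. The left
side of (\ref{bochner}) is found to equal
\[
\int_M\sum_{a,b}S_{ab}W_{ab}
+\int_{\partial M}\sum_{a,b}S_{ab}\,h(\nabla u_a,\nabla u_b).
\]
Each integrand is the trace of a product of two positive semidefinite
matrices, and is therefore nonnegative.
\end{proof}

For $N=1$ and $S=1$, Lemma \ref{bochner-lemma} gives
$\lambda_1\geq n\rho/(n-1)$, which is (\ref{nK-bound}).

We next express such integrals through the spectrum. Put
\[
C_{abj}=\int_Mu_au_bu_j,\qquad
x_{abj}=\frac{\lambda_a+\lambda_b-\lambda_j}{2},
\]
and for a polynomial $f(x)$ of degree at most three, put
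\[
[f]_{ab}=\sum_{j=0}^\infty f(x_{abj})\,C_{abj}^2 .
\]

\begin{lemma}\label{moment-lemma}
We have $\int_MG_{ab}u_j=x_{abj}C_{abj}$. The series $[f]_{ab}$ converges
absolutely, and
\begin{gather*}
[1]_{ab}=\int_MF_{ab}^2,\qquad [x]_{ab}=\int_MF_{ab}G_{ab},\qquad
[x^2]_{ab}=\int_MG_{ab}^2,\\
[x^3]_{ab}=\frac{\lambda_a+\lambda_b}{2}\int_MG_{ab}^2
-\frac12\int_M|\nabla G_{ab}|^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Both $F_{ab}$ and $u_j$ satisfy the Neumann condition, so the first formula
follows on integrating (\ref{leibniz}) against $u_j$. The rest is Parseval's
identity, together with
\begin{equation}\label{parseval}
\int_M\langle\nabla\phi,\nabla\psi\rangle
=\sum_j\lambda_j\Big(\int_M\phi u_j\Big)\Big(\int_M\psi u_j\Big).
\end{equation}
Formula (\ref{parseval}) holds for all $\phi,\psi$ in $H^1(M)$, the form
domain of the closed or Neumann Laplacian. No boundary condition on $G_{ab}$
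is needed.
\end{proof}

The two lemmas combine into the inequality that we shall test.

\begin{theorem}\label{test-thm}
Suppose that $\Ric\geq\rho$. Let $w_1,\dots,w_N$ be positive numbers and let
$(\beta_{ab})$ be a constant positive semidefinite symmetric matrix. Then
\begin{equation}\label{B-def}
\mathcal B:=\sum_{a,b}w_aw_b
\Big[(x+\beta_{ab})\Big(x^2-\rho x-\frac{\lambda_a\lambda_b}{n}\Big)\Big]_{ab}
\geq0 .
\end{equation}
\end{theorem}

\begin{proof}
The matrix $S_{ab}=w_aw_b(G_{ab}+\beta_{ab}F_{ab})$ is positive semidefinite.
The $j$-th Fourier coefficient of $S_{ab}$ is
$w_aw_b(x_{abj}+\beta_{ab})C_{abj}$. By Lemma \ref{moment-lemma} and
(\ref{parseval}), the left side of (\ref{bochner}) for this $S$ equals
$\mathcal B$.
\end{proof}

\section{Proof of the Main Result}\label{sec-proofs}

We scale the metric so that the eigenvalues to be counted are those in
$(0,1]$. For a real parameter $t$ with $1/n\leq t<2/n$, set
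\begin{equation}\label{param}
\theta=2-nt,\qquad \rho=\frac{3-(n+2)t}{2},\qquad
\kappa=\frac{n(1+t)}{\theta}.
\end{equation}
As $t$ increases, $\kappa$ increases from $n+1$ to infinity. Solving for $t$
gives
\begin{equation}\label{rho-kappa}
t=\frac{2\kappa-n}{n(\kappa+1)},\qquad
\rho=\frac{(n-4)\kappa+n(n+5)}{2n(\kappa+1)} .
\end{equation}
The conditions $\rho\geq\frac12$, $\ t\leq\frac{2}{n+2}$ and
$\kappa\leq\frac{n(n+4)}{4}$ are equivalent.

For a fully symmetric array $T=(T_{abc})$ and $y,z\in\mathbf R^N$, we write
$T(y)$ for the matrix with entries $\sum_cT_{abc}y_c$, and $T(y,z)$ for the
vector $T(y)z$.

\begin{theorem}\label{count-thm}
Let $t,\theta,\rho,\kappa$ be as in \textup{(\ref{param})}. Suppose that
$\Ric\geq\rho$, and that
\[
\textup{(A)}\quad\rho\geq\tfrac12\qquad\text{or}\qquad
\textup{(B)}\quad\lambda_1\geq1 .
\]
Let $N$ be the number of eigenvalues in $(0,1]$. Then $N\leq\kappa$.

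If $N=\kappa$, then $\lambda_1=\dots=\lambda_N=1$, and
\[
\Phi=\sqrt{n/N}\,(u_1,\dots,u_N)^T,\qquad \Pi=(n/N)\,G
\]
have the following properties.
\begin{enumerate}
\item $|\Phi|^2=n$.
\item $\Pi=\theta I-t\,\Phi\Phi^T+T(\Phi)$ for a constant fully symmetric
array $T$.
\item At each point, $\Pi$ is an orthogonal projection of rank $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $N\geq1$. In both cases
\begin{equation}\label{range}
\tfrac12\leq\lambda_a\leq1\quad\text{for }1\leq a\leq N,\qquad
\lambda_j>1\quad\text{for }j>N,
\end{equation}
where in Case (A) we use (\ref{nK-bound}). Take
\[
w_a=\lambda_a^{-3},\qquad Y=\sum_a\lambda_a^{-1},\qquad
P_{ab}(x)=\Big(\frac12-x\Big)(x+t\lambda_a\lambda_b)^2 .
\]
Let $\beta,\gamma,\omega$ be the functions of Lemma \ref{poly-lemma}, and let
$\beta_{ab},\gamma_{ab},\omega_{ab}$ be their values at
$p=\lambda_a\lambda_b$. By that lemma, we can write
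\begin{equation}\label{positive-coeff}
\beta_{ab}=\sum_{l=0}^2\beta_l\lambda_a^l\lambda_b^l,\qquad
\gamma_{ab}=\sum_{l=0}^2\gamma_l\lambda_a^l\lambda_b^l,\qquad
\omega_{ab}=\sum_{l=0}^2\omega_l\lambda_a^l\lambda_b^l
\end{equation}
with nonnegative coefficients and with
$\sum_l\omega_l=\omega(1)=(1+t)^2/(2\kappa)$. In Case (A) these are the
coefficients of the polynomials $\beta,\gamma,\omega$. In Case (B) every
$\lambda_a$ equals $1$, and we use only the terms with $l=0$, with the
positive coefficients $\beta(1),\gamma(1),\omega(1)$.

In particular $(\beta_{ab})$ is positive semidefinite, so $\mathcal B\geq0$ by
Theorem \ref{test-thm}. Apply $[\,\cdot\,]_{ab}$ to the identity
(\ref{poly-id}), multiply by $w_aw_b$ and sum. This gives
\begin{equation}\label{sum-rule}
0=\mathcal B+\sum_{a,b}w_aw_b[P_{ab}]_{ab}+\Gamma+\Omega,
\end{equation}
where
\[
\Gamma=\sum_{a,b}w_aw_b\gamma_{ab}\int_MF_{ab}G_{ab},\qquad
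\Omega=\sum_{a,b}w_aw_b\omega_{ab}\int_MF_{ab}^2 .
\]

\smallskip
\emph{The terms $\Gamma$ and $\Omega$.}
Let $\phi_l=\sum_aw_a\lambda_a^lu_a^2$. For $l\leq2$ we have
$\int_M\phi_l=\sum_a\lambda_a^{l-3}\geq Y$. Since
$F_{ab}G_{ab}=\frac14\langle\nabla u_a^2,\nabla u_b^2\rangle$ and
$F_{ab}^2=u_a^2u_b^2$, we get from (\ref{positive-coeff}) and the
Cauchy--Schwarz inequality
\begin{equation}\label{gamma-omega}
\Gamma=\sum_l\frac{\gamma_l}{4}\int_M|\nabla\phi_l|^2\geq0,\qquad
\Omega=\sum_l\omega_l\int_M\phi_l^2\geq\frac{(1+t)^2}{2\kappa}Y^2 .
\end{equation}

It remains to estimate the second term of (\ref{sum-rule}). Write it as
$E_0+E_1+E_2$, according as $j=0$, $\ 1\leq j\leq N$, or $j>N$ in the series
$[P_{ab}]_{ab}$.

\smallskip
\emph{The term $E_0$.}
Here $C_{ab0}=\delta_{ab}$ and $x_{aa0}=\lambda_a$. By (\ref{range}) and Lemma
\ref{weight-lemma},
\begin{equation}\label{E0}
E_0=-\sum_a\frac{(1+t\lambda_a)^2}{2}\cdot\frac{2\lambda_a-1}{\lambda_a^4}
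\geq-\frac{(1+t)^2}{2}(2Y-N).
\end{equation}

\smallskip
\emph{The term $E_1$.}
The numbers $C_{abc}$ are symmetric in $a,b,c$. Hence
\[
E_1=\frac13\sum_{a,b,c}w_aw_bw_c\,C_{abc}^2
\Big\{\lambda_c^3P_{ab}(x_{abc})+\lambda_a^3P_{bc}(x_{bca})
+\lambda_b^3P_{ca}(x_{cab})\Big\}.
\]
The expression in braces is nonnegative by (\ref{range}) and Lemma
\ref{triple-lemma}. Thus $E_1\geq0$.

\smallskip
\emph{The term $E_2$.}
If $j>N$, then $x_{abj}<\frac12$ by (\ref{range}), and so
$P_{ab}(x_{abj})\geq0$. Thus $E_2\geq0$, and
\begin{equation}\label{E2}
E_2=0\ \text{ only if }\ (x_{abj}+t\lambda_a\lambda_b)\,C_{abj}=0
\ \text{ for all $a$, $b$ and all } j>N .
\end{equation}

\smallskip
Inserting these estimates in (\ref{sum-rule}) and dividing by
$(1+t)^2/(2\kappa)$, we obtain
\[
0\geq Y^2-\kappa(2Y-N)=(Y-\kappa)^2+\kappa(N-\kappa).
\]
Therefore $N\leq\kappa$.

Now suppose that $N=\kappa$. Then $Y=N$, so every $\lambda_a$ equals $1$.
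Moreover all of the above estimates are equalities. Equality for $\Omega$ in
(\ref{gamma-omega}) means that $\sum_au_a^2$ is constant, hence equal to $N$.
This is Property 1. By Lemma \ref{moment-lemma} and (\ref{E2}),
\[
G_{ab}+tF_{ab}=\sum_j(x_{abj}+t)C_{abj}u_j
=(1+t)\delta_{ab}+\Big(\frac12+t\Big)\sum_cC_{abc}u_c .
\]
Multiplying by $n/N$ and using $n(1+t)/N=\theta$, we get Property 2, with
$T_{abc}=(\frac12+t)\sqrt{n/N}\,C_{abc}$.

Since $\sum_au_a^2=N$, we have $\tr F^2=N^2$ and $\tr(FG)=0$, and
(\ref{leibniz}) gives $\tr G=N$. Consider the polynomial
$f(x)=(\frac12-x)(x+t)$. In the series $[f]_{ab}$, the terms with
$1\leq j\leq N$ vanish because $x_{abj}=\frac12$, and those with $j>N$ vanish
by (\ref{E2}). So by Lemma \ref{moment-lemma},
\[
-\frac{1+t}{2}N=\sum_{a,b}[f]_{ab}=-\int_M\tr G^2+\frac t2N^2 .
\]
As $1+t=\theta N/n$ and $nt+\theta=2$, this says that
$\int_M\tr G^2=N^2/n$. On the other hand, $G$ is positive semidefinite of rank
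at most $n$, so that
\[
\tr G^2\geq\frac{(\tr G)^2}{n}=\frac{N^2}{n}
\]
at each point, with equality only if $G$ has exactly $n$ nonzero eigenvalues,
all equal to $N/n$. Property 3 follows.
\end{proof}

To identify the equality case we use the classification of submanifolds with
planar geodesics, due to Little \cite{li} and Sakamoto \cite{sa}. It states
that \emph{if every geodesic of a connected submanifold of dimension $n\geq2$
of a Euclidean space lies in a $2$-plane, then the submanifold is an open
subset of an affine $n$-plane, of a round $n$-sphere, or of a real, complex or
quaternionic projective space or the Cayley plane in its standard (Veronese)
embedding, up to congruence and dilation}. The standard embeddings induce the
symmetric metrics.

\begin{theorem}\label{rigid-thm}
Let $u_1,\dots,u_N$ be closed or Neumann eigenfunctions of $M$ for which
Properties 1--3 of Theorem \ref{count-thm} hold with some $t>0$. Then $M$ has
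no boundary and is isometric to a compact symmetric space of rank one.
\end{theorem}

\begin{proof}
We have $\Pi=d\Phi\,(d\Phi)^T$. By Property 3, $\Phi:M\to\mathbf R^N$ is an
isometric immersion, and $\Pi$ is the orthogonal projection onto its tangent
space. At a boundary point the Neumann condition would give $d\Phi(\nu)=0$.
Hence $\partial M$ is empty.

We identify tangent vectors with their images in $\mathbf R^N$, and denote the
second fundamental form of $\Phi$ by $B$. By Property 1 the position vector
$\Phi$ is normal, and
\begin{equation}\label{position}
\langle\Phi,B(X,Z)\rangle=-\langle X,Z\rangle
\end{equation}
for tangent vectors $X,Z$. Differentiating Property 2 along $X$ gives
\[
\partial_X\Pi=T(X)-t(X\Phi^T+\Phi X^T).
\]
Differentiating $\Pi Z=Z$ for a tangent field $Z$, and $\Pi\xi=0$ for a normal
field $\xi$, we see that $(\partial_X\Pi)Z=B(X,Z)$ and that
$(\partial_X\Pi)\xi$ is tangent. Consequently
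\begin{gather}
T(X,Z)=B(X,Z)+t\langle X,Z\rangle\Phi,\label{T-tan}\\
T(X,\xi)\ \text{ is tangent for every normal vector }\xi.\label{T-nor}
\end{gather}
By (\ref{T-tan}) the vector $T(X,X)$ is normal, so that
$\langle T(X,X),X\rangle=0$ for every tangent field $X$. Differentiate this
along $Z$ and use the symmetry of $T$. The result is
$\langle T(X,X),B(X,Z)\rangle=0$, which by (\ref{position}) and (\ref{T-tan})
means
\begin{equation}\label{isotropic}
\langle B(X,X),B(X,Z)\rangle=t|X|^2\langle X,Z\rangle .
\end{equation}

Let $y(s)$ be the image under $\Phi$ of a unit speed geodesic. Then
$y''=B(y',y')=T(y',y')-ty$, and so
\[
y'''=2T(y',y'')-ty' .
\]
By (\ref{T-nor}), $y'''$ is tangent. If $Z$ is a tangent field along $y$, then
$\langle y'',Z\rangle=0$, and (\ref{isotropic}) gives
\[
\langle y''',Z\rangle=-\langle B(y',y'),B(y',Z)\rangle=-t\langle y',Z\rangle .
\]
Hence $y'''=-ty'$, and $y$ is a plane circle of radius $1/\sqrt t$.

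By the theorem of Little and Sakamoto, $\Phi$ maps a neighborhood of each point
onto an open subset of a round sphere or of a standardly embedded projective
space. These models are compact connected real analytic submanifolds, so two
of them that share an open subset coincide. As $M$ is connected, $\Phi$ takes
values in a single model $V$, and $\Phi:M\to V$ is a Riemannian covering. The
models are simply connected, except for $\mathbf{RP}^n$, whose only nontrivial
connected covering is the round sphere. In all cases $M$ is a compact
symmetric space of rank one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm} (The Main Result)]
Choose $t$ so that $\kappa=k$. By (\ref{rho-kappa}),
$\rho=1/\Lambda(n,k)$, and $\rho\geq\frac12$ because $k\leq n(n+4)/4$. Rescale
the metric so that $(n-1)K=\rho$. Then (\ref{main-bound}) becomes
$\lambda_k\geq1$.

Suppose that $\lambda_k\leq1$. Then $N\geq k=\kappa$, and Case (A) of Theorem
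\ref{count-thm} gives $N=k$ and $\lambda_1=\dots=\lambda_k=1$. This proves
(\ref{main-bound}). It also shows, by Theorem \ref{rigid-thm}, that in the
case of equality $M$ is a compact symmetric space of rank one whose first
eigenvalue is $1$ and has multiplicity $k$. By (\ref{table}) its Einstein
constant is $1/\Lambda(n,k)=(n-1)K$. It is not $\mathbf{RP}^n$, because
$n(n+3)/2>n(n+4)/4$. Conversely, (\ref{table}) shows that equality holds for
the spaces listed in the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cp}]
Take $t=2/(n+2)$, so that $\rho=\frac12$ and $\kappa=n(n+4)/4$. Rescale the
metric so that $(n-1)K=\frac12$, and apply Theorems \ref{count-thm} and
\ref{rigid-thm}. The only $n$-dimensional space in (\ref{table}) with
$k=n(n+4)/4$ is $\mathbf{CP}^{n/2}$, where $\mathbf{CP}^1=S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult-thm}]
Rescale the metric so that $\lambda_1=1$, and choose $t$ so that $\kappa=k$. By
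(\ref{rho-kappa}) we must show that $(n-1)K\leq\rho$. Suppose that
$(n-1)K\geq\rho$. Then Case (B) of Theorem \ref{count-thm} applies, with
$N=\kappa$. By Theorem \ref{rigid-thm} and (\ref{table}), $M$ is a compact
symmetric space of rank one with $\Ric=\rho$. In particular $(n-1)K=\rho$. This
proves the inequality and the necessity of the condition for equality. Its
sufficiency is read off from (\ref{table}).
\end{proof}

\section{Proof of the Pinching Theorem}\label{sec-pinch}

We run the proof of Theorem \ref{count-thm} on a limit space. Let $M_i$ be
closed $n$-manifolds with $\Ric\geq\rho>0$, with normalized volume measures,
and with diameters bounded away from zero. After passing to a subsequence,
they converge in the measured Gromov--Hausdorff sense to a compact
$\mathrm{RCD}(\rho,n)$ space $(X,d_X,\mathfrak m)$ that is not a point. We use
the following known facts.

\begin{enumerate}
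\item[(L1)] The Laplacian of $X$ has discrete spectrum, and
$\lambda_j(M_i)\to\lambda_j(X)$ for each $j$. Along a subsequence, the
eigenfunctions $u_j^i$ converge uniformly and strongly in $H^{1,2}$ to a
complete orthonormal system of eigenfunctions $u_j$ of $X$. For each $j$ they
are uniformly Lipschitz. The functions
$\langle\nabla u_a^i,\nabla u_b^i\rangle$ converge strongly in $L^2$ to
$\langle\nabla u_a,\nabla u_b\rangle$. See \cite{cc3,gms,ah}.

\item[(L2)] If $\phi_i\to\phi$ strongly in $L^2$ and
$\int_{M_i}|\nabla\phi_i|^2$ is bounded, then $\phi\in H^{1,2}(X)$ and
$\int_X|\nabla\phi|^2\leq\liminf\int_{M_i}|\nabla\phi_i|^2$. See \cite{gms}.

\item[(L3)] The tangent spaces of $X$ have almost everywhere the same dimension
$n'\leq n$ \cite{bs,gp}. If $n'=n$, then $\mathfrak m$ is a constant multiple
of the Hausdorff measure $\mathcal H^n$ \cite{ho}.

\item[(L4)] Let $(X,d_X,\mathcal H^n)$ be a compact $\mathrm{RCD}(\rho,n)$
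space that has finitely many eigenfunctions $\psi_a$ such that
$\sum_ad\psi_a\otimes d\psi_a$ equals its Riemannian metric almost everywhere.
Then $X$ is isometric to a smooth closed Riemannian $n$-manifold. This is a
theorem of Huang \cite{hu}.

\item[(L5)] If $X$ is a smooth closed Riemannian $n$-manifold, then $M_i$ is
diffeomorphic to $X$ for large $i$ \cite[Theorem A.1.12]{cc1}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{pinch-thm}]
If the theorem is false for some $n$ and $\eta$, there is a sequence of
counterexamples $M_i$ with $\epsilon_i\to0$ and with the same index $k$. Choose
$t$ so that $\kappa=k$, and rescale all the metrics by the same factor so that
$\Ric\geq\rho=1/\Lambda(n,k)\geq\frac12$. Then
$\limsup\lambda_k(M_i)\leq1$. The Zhong--Yang estimate
$\lambda_1\geq\pi^2/d^2$ bounds the diameters from below. So we may pass to a
limit $X$ as above.

Write $\lambda_j$ for $\lambda_j(X)$, and let $N$ be the number of these
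eigenvalues in $(0,1]$. By (L1) and (\ref{nK-bound}), we have $N\geq k$, and
(\ref{range}) holds on $X$. Define $F$, $G$, $w_a$ and $\beta_{ab}$ on $X$ as
in Case (A) of Theorem \ref{count-thm}.

Apply Theorem \ref{test-thm} on $M_i$ to its first $N$ nonconstant
eigenfunctions, with these fixed numbers $w_a$ and $\beta_{ab}$. Mark the
quantities on $M_i$ with a superscript $i$, and put
$p^i_{ab}=\lambda^i_a\lambda^i_b$. By Lemma \ref{moment-lemma}, the inequality
(\ref{B-def}) reads
\begin{align*}
\frac12\sum_{a,b}w_aw_b\int_{M_i}|\nabla G^i_{ab}|^2
\leq\sum_{a,b}w_aw_b\int_{M_i}\Big\{&
\Big(\frac{\lambda^i_a+\lambda^i_b}{2}+\beta_{ab}-\rho\Big)(G^i_{ab})^2\\
&-\Big(\rho\beta_{ab}+\frac{p^i_{ab}}{n}\Big)F^i_{ab}G^i_{ab}
-\frac{\beta_{ab}\,p^i_{ab}}{n}(F^i_{ab})^2\Big\}.
\end{align*}
By (L1), the right side converges to the same expression on $X$. Since the
weights are positive, (L2) shows that $G_{ab}\in H^{1,2}(X)$ and that the
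inequality holds on $X$.

The product rule (\ref{leibniz}) holds for Lipschitz eigenfunctions of $X$, and
(\ref{parseval}) holds in $H^{1,2}(X)$ by the spectral theorem. So Lemma
\ref{moment-lemma} is valid on $X$, and the inequality just obtained says that
$\mathcal B\geq0$ on $X$. By (L3), $G$ has rank at most $n$ almost everywhere.
The proof of Theorem \ref{count-thm} used nothing about the space beyond
(\ref{range}), the product rule, Lemma \ref{moment-lemma}, the inequality
$\mathcal B\geq0$ and this rank bound. It therefore applies to $X$. We conclude
that $N=k$, that $\lambda_1=\dots=\lambda_k=1$, and that Properties 1--3 hold
almost everywhere on $X$.

By Property 3, the gradients of the components $\Phi_a$ of $\Phi$ span an
$n$-dimensional space at almost every point. Hence $n'=n$, and $\mathfrak m$ is
a multiple of $\mathcal H^n$ by (L3). Property 3 also shows that
$\sum_ad\Phi_a\otimes d\Phi_a$ is the Riemannian metric of $X$. By (L4), $X$ is
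a smooth closed Riemannian manifold, and $\mathfrak m$ is its normalized volume
measure. The $u_a$ are then smooth, and Properties 1--3 hold everywhere.

By Theorem \ref{rigid-thm}, $X$ is a compact symmetric space of rank one. Its
first eigenvalue is $1$ and has multiplicity $k\leq n(n+4)/4$. So it is one of
the first four spaces in (\ref{table}), with Einstein constant $\rho$. By (L5),
$M_i$ is diffeomorphic to $X$ for large $i$, and $M_i\to X$ in the
Gromov--Hausdorff distance. This contradicts the choice of the $M_i$.
\end{proof}

\section{Functions}\label{sec-functions}

This section establishes the three algebraic facts that were used in the proof
of Theorem \ref{count-thm}. The numbers $t,\theta,\rho,\kappa$ are those of
(\ref{param}).

\begin{lemma}\label{poly-lemma}
Define polynomials in $p$ by
\begin{align*}
\beta(p)&=\Big(\rho-\frac12\Big)+2tp,\\
\gamma(p)&=\rho\Big(\rho-\frac12\Big)+\Big((2\rho-1)t+\frac1n\Big)p+t^2p^2,\\
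\omega(p)&=\frac1n\Big(\rho-\frac12\Big)p+t\Big(\frac2n-\frac t2\Big)p^2 .
\end{align*}
Then for all $x$ and $p$,
\begin{equation}\label{poly-id}
\big(x+\beta(p)\big)\Big(x^2-\rho x-\frac pn\Big)
+\Big(\frac12-x\Big)(x+tp)^2+\gamma(p)\,x+\omega(p)=0 .
\end{equation}
If $\rho\geq\frac12$, all coefficients of $\beta$, $\gamma$ and $\omega$ are
nonnegative. For every $t\in[1/n,2/n)$,
\[
\beta(1)=\frac\theta2+t>0,\qquad
\gamma(1)=\frac\theta4\Big(1+\theta+\frac2n\Big)>0,\qquad
\omega(1)=\frac{(1+t)^2}{2\kappa}>0 .
\]
\end{lemma}

\begin{proof}
The first two terms of (\ref{poly-id}) add up to
\[
\Big(\beta-\rho+\frac12-2tp\Big)x^2
-\Big(\rho\beta+\frac pn-tp+t^2p^2\Big)x
-\Big(\frac{\beta p}{n}-\frac{t^2p^2}{2}\Big).
\]
With $\beta=\beta(p)$, the three brackets are $0$, $\gamma(p)$ and $\omega(p)$.
This proves (\ref{poly-id}). The signs of the coefficients are clear from
$0<t<2/n$. Finally, $\rho=\frac12(1+\theta-2t)$ and
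$\frac1n-\frac t2=\frac{\theta}{2n}$. Hence $\beta(1)=\frac12(\theta+2t)$, and
\begin{align*}
\gamma(1)&=\frac{(1+\theta-2t)(\theta+2t)}{4}+\frac1n-t+t^2
=\frac{\theta+\theta^2}{4}+\frac{\theta}{2n},\\
\omega(1)&=\frac{\theta+2t-nt^2}{2n}=\frac{\theta(1+t)}{2n}
=\frac{(1+t)^2}{2\kappa}.\qedhere
\end{align*}
\end{proof}

The next lemma is the reason for the weights $\lambda_a^{-3}$. One of the
three terms in it can be negative.

\begin{lemma}\label{triple-lemma}
Let $\ell_1,\ell_2,\ell_3\in[\frac12,1]$, and put
$x_i=\frac12(\ell_1+\ell_2+\ell_3)-\ell_i$. Then for every $t\geq0$,
\[
\sum_{i=1}^3\ell_i^3\Big(\frac12-x_i\Big)
\Big(x_i+\frac{t\,\ell_1\ell_2\ell_3}{\ell_i}\Big)^2\geq0 .
\]
\end{lemma}

\begin{proof}
Assume that $\ell_1\leq\ell_2\leq\ell_3$. Then $x_1\geq x_2\geq x_3$, and
$x_3\geq0$ because $\ell_1+\ell_2\geq1\geq\ell_3$. Also
\[
\ell_1=x_2+x_3,\qquad \ell_2=x_1+x_3,\qquad \ell_3=x_1+x_2 .
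\]
Put $\tau=t\ell_1\ell_2\ell_3$ and
\[
A_i=\ell_i(\ell_ix_i+\tau)^2=\ell_i^3x_i^2+2\tau\ell_i^2x_i+\tau^2\ell_i\geq0 .
\]
The sum in the lemma is $\sum_i(\frac12-x_i)A_i$. It is nonnegative if
$x_1\leq\frac12$. Suppose that $x_1>\frac12$. Since $\ell_2,\ell_3\leq1$, we
have $\frac12-x_i\geq x_1-\frac12$ for $i=2,3$, and so
\[
\sum_i\Big(\frac12-x_i\Big)A_i\geq\Big(x_1-\frac12\Big)(A_2+A_3-A_1).
\]
We show that $A_2+A_3\geq A_1$ by comparing the coefficients of each power of
$\tau$. For the constant terms,
\begin{align*}
\ell_2^3x_2^2+\ell_3^3x_3^2
&\geq x_1^2\big[(x_1+3x_3)x_2^2+(x_1+3x_2)x_3^2\big]\\
&\geq x_1^2\big[(x_2+3x_3)x_2^2+(x_3+3x_2)x_3^2\big]=\ell_1^3x_1^2 .
\end{align*}
For the linear terms,
\[
\ell_2^2x_2+\ell_3^2x_3
\geq x_1\big[(x_1+2x_3)x_2+(x_1+2x_2)x_3\big]
\geq x_1(x_2+x_3)^2=\ell_1^2x_1 .
\]
For the quadratic terms, $\ell_2+\ell_3\geq\ell_1$.
\end{proof}

\begin{lemma}\label{weight-lemma}
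For $\frac12\leq\ell\leq1$,
\[
0\leq\frac{2\ell-1}{\ell^4}\leq\frac2\ell-1 .
\]
\end{lemma}

\begin{proof}
The first inequality is clear. The second follows from
\[
\frac2\ell-1-\frac{2\ell-1}{\ell^4}=\frac{(1-\ell)^3(1+\ell)}{\ell^4}.\qedhere
\]
\end{proof}

\end{document}
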